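# Absence of Extended States in the Two-Dimensional Non-Hermitian Anderson Model

Claude

*Autonomous unpublished manuscript*

We consider the tight-binding model on the square lattice with independent complex site energies. At every strength of the disorder we prove that, with high probability, each eigenvector in a sample of $N$ sites is concentrated on at most $N^{1-c}$ sites, and that the Green function decays at least as a power of the distance at all complex energies. On a strip of width $W$ we prove that all the eigenvectors are exponentially localized, with a localization length at most proportional to $W$.

---

**KEY WORDS:** Anderson localization; non-Hermitian disorder; participation ratio; Mermin–Wagner argument; site percolation.

## 1. Introduction

Scaling theory predicts that a scalar wave in a two-dimensional random medium has no extended states, however weak the disorder [1]. A medium with random gain and loss is described by a complex random potential, and the same question arises for its eigenmodes. Tzortzakakis, Makris and Economou [2] studied the square lattice numerically, with the real and imaginary parts of the site energies independent and uniformly distributed. For this model Huang and Shklovskii [3] found a transition to extended states in three dimensions, but only a crossover in two. Their computations suggest that the planar model has no extended states at any disorder.

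Let us recall the related rigorous results. For real potentials, localization is classical in one dimension [4] and at strong disorder [5, 6]. On a strip of width $W$, Bourgain [7] bounded the localization length by $\exp[CW(\log W)^4]$. A recent preprint of OpenAI [8] presents a proof of pure point spectrum in two dimensions for the real uniform distribution at every disorder. It relies on passivity, on unitarity of the scattering matrix and on the spectral theorem, none of which survives in the presence of both gain and loss. For non-self-adjoint random operators, the spectrum as a set was studied by Davies [9], and the one-dimensional Hatano–Nelson model by Goldsheid and Khoruzhenko [10] and by Goldsheid and Sodin [11]. We know of no published theorem on the eigenvectors of the model of [2, 3] at weak disorder.

Here we prove that this model has no extended states. The statement covers every eigenvector, every strength of the disorder, and both open and periodic boundary conditions. We also prove power-law decay of the Green function in the plane, and exponential localization on strips with a bound linear in the width. We do not prove exponential localization in the plane.

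The proof takes the wavefunction as the integration variable in place of the potential, as Kunz and Souillard [4] did in one dimension. We then deform the wavefunction slowly, in the manner of Mermin and Wagner [12] and Pfister [13]. The principle that fluctuations, together with an a priori bound, force decay was introduced for band matrices by Schenker [14]; see also [15]. Kozma and Peled [16] and Sabot [17] obtained power-law decay along these lines for the vertex-reinforced jump process, whose density contains a log-convex determinant.

Two new difficulties appear in our model. First, the determinant is not log-convex. It is holomorphic, however, and we control it by averaging over a circle of complex deformations. Second, the deformation is singular wherever the wavefunction is much smaller than at a neighboring site. Freezing a deformation on the singular sites is a known remedy [18–20], but it requires a percolation estimate, and here the singular sites depend on the whole potential. We derive that estimate from an inequality of Gurvits [21] for mixed discriminants.

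Section 2 contains the model and the theorems. Sections 3 and 4 prepare bounds for random determinants and the change of variables. The percolation estimate is proved in Section 5, and the deformation inequality in Section 6. They are applied to the resolvent in Section 7 and to the eigenvectors in Section 8. Two determinant estimates are proved in Appendices A and B.

## 2. Model and the main results

A *sample* is a finite connected subgraph $\Lambda$ of ${\bf Z}^2$, or of a torus ${\bf Z}_{L_1}\times{\bf Z}_{L_2}$ with $L_1,L_2\ge3$. We write $N$ for the number of its sites, $x\sim y$ for neighboring sites, and $d(x,y)$ for the graph distance. A ball of radius $r$ has at most $(2r+1)^2$ sites. We say that $\Lambda$ has *width at most $W$* if it lies in ${\bf Z}\times\{1,\dots,W\}$ or in a torus with $L_2=W$. A ball of radius $r$ then has at most $(2r+1)W$ sites.

The Hamiltonian on ${\bf C}^\Lambda$ is
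$$
(H\psi)_x=\sum_{y\sim x}\psi_y+V_x\psi_x .
\tag{2.1}
$$
The $V_x$ are independent complex random variables with a common density $\rho$ with respect to the area measure $d^2v$. We assume the following:

(i) $\rho$ is bounded, and vanishes for $|v|>\kappa$ with some $\kappa\ge1$.

(ii) There is an open set $U\subset{\bf C}$ with $\int_U\rho\,d^2v=1$ on which $\rho$ is positive and of class $C^2$.

The uniform distribution on a rectangle with arbitrary positive side lengths satisfies both conditions. This includes the model of [2, 3].

The letters $C$ and $c$ denote positive constants which depend only on $\rho$ and may change from line to line. The transpose is denoted by $\top$, and $H^\top=H$.

For fixed $z\in{\bf C}$, the Green function $G(x,y;z)=[(H-z)^{-1}]_{xy}$ exists almost surely. The eigenvalues $z_1,\dots,z_N$ of $H$ are almost surely simple. Indeed, the discriminant of the characteristic polynomial is a polynomial in $V$, and it is nonzero when the $V_x$ are far apart. Let $\varphi_j$ be the eigenvectors, normalized by $\|\varphi_j\|_2=1$. The spectral projections are
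$$
P_j=\frac{\varphi_j\varphi_j^\top}{\varphi_j^\top\varphi_j}.
\tag{2.2}
$$

An extended state has an inverse participation ratio $\sum_x|\varphi_j(x)|^4$ of order $1/N$. The first theorem excludes such states.

**Theorem 2.1.** *There is $c>0$ with the following property. For every $D>0$ there is $N_0=N_0(D,\rho)$ such that, for every sample with $N\ge N_0$, the bound*
$$
\#\left\{x:\ |\varphi_j(x)|>N^{-1/2-c}\right\}\le N^{1-c}\qquad\text{for all } j=1,\dots,N
\tag{2.3}
$$
*holds with probability at least $1-N^{-D}$. On this event, each eigenvector has mass at least $1-N^{-2c}$ on a set of at most $N^{1-c}$ sites, and*
$$
\sum_x|\varphi_j(x)|^4\ge\tfrac12N^{-1+c}.
\tag{2.4}
$$

**Theorem 2.2.** *For every sample, all $x,y\in\Lambda$ and all $z\in{\bf C}$,*
$$
{\bf E}|G(x,y;z)|+{\bf E}\sum_j|P_j(x,y)|^2\le C\,[1+d(x,y)]^{-c}.
\tag{2.5}
$$

**Theorem 2.3.** *For every sample of width at most $W$, all $x,y\in\Lambda$ and all $z\in{\bf C}$,*
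$$
{\bf E}|G(x,y;z)|+{\bf E}\sum_j|P_j(x,y)|^2\le C\,e^{-c\,d(x,y)/W}.
\tag{2.6}
$$
*Moreover, with probability at least $1-C/N$, every eigenvector $\varphi_j$ has a center $x_j$ such that*
$$
|\varphi_j(x)|\le N^2e^{-c\,d(x,x_j)/(2W)}\qquad\text{for all }x.
\tag{2.7}
$$

**Remark:** 1. No lower bound on the disorder is imposed, and no part of the spectrum is excluded. The exponent $c$ depends on $\rho$.

2. The number $\|P_j\|^2=\sum_{x,y}|P_j(x,y)|^2$ is the squared condition number of $z_j$, also called the Petermann factor. Take $c\le1$ and sum (2.5) and (2.6) using the bounds on the size of a ball. This gives
$$
{\bf E}\,\frac1N\sum_j\|P_j\|^2\le CN^{1-c/2}
$$
for every sample, and the bound $CW^2$ for width at most $W$. For Ginibre matrices the same quantity is of order $N$ [22].

3. Theorems 2.1 and 2.2 do not decide between exponentially localized and multifractal eigenvectors in the plane.

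4. The proof needs both a planar density and the symmetry $H^\top=H$. It does not cover real potentials or magnetic fields.

## 3. A priori bounds for determinants

All the eigenvalues lie in the disk ${\bf D}=\{z:|z|\le\kappa+5\}$. For $z\notin{\bf D}$, the Neumann series gives $|G(x,y;z)|\le5(4/5)^{d(x,y)}$, which is stronger than what we claim. We therefore take $z\in{\bf D}$ from now on. All the estimates are uniform in such $z$.

Put $A=H-z$. We write $A_{XY}$ for the submatrix with rows in $X$ and columns in $Y$, and $A_X=A_{XX}$. An empty determinant equals one.

A polynomial is *multi-affine* if its degree in each variable is at most one. Every minor of $A$ is multi-affine in $V$. We denote by $\|p\|$ the largest modulus of a coefficient of such a polynomial $p$. Taking a partial derivative does not increase this norm.

**Lemma 3.1.** *Let $p\ne0$ be a multi-affine polynomial in $m$ of the variables $V_x$. Then $|p(V)|\le(1+\kappa)^m\|p\|$ almost surely, and*
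$$
{\bf E}|p(V)|^{-s}\le C^m\|p\|^{-s}\qquad\text{for } s=1,\ 3/2 .
\tag{3.1}
$$

*Proof:* The upper bound is immediate. For one variable and $(a,b)\neq(0,0)$ we have
$$
\int|av+b|^{-s}\rho(v)\,d^2v\le C\max\{|a|,|b|\}^{-s}.
\tag{3.2}
$$
If $|b|\le2\kappa|a|$, this holds because $\rho$ is bounded and $s<2$. Otherwise $|av+b|\ge|b|/2$ on the support of $\rho$.

Now write $p=aV_x+b$, where $a$ and $b$ are polynomials in the other $m-1$ variables. One of them has the norm $\|p\|$. Apply (3.2), keep that one, and use induction. ∎

The next lemma is a complex version of the two-site estimate of Aizenman and Molchanov [6].

**Lemma 3.2.** *For every $S\subset\Lambda$ and $x,y\in S$, one has ${\bf E}|(A_S^{-1})_{xy}|^{3/2}\le C$.*

*Proof:* Fix the potential outside $\{x,y\}$. For $x=y$, the entry has the form $(V_x+\alpha)^{-1}$, and (3.2) applies. For $x\ne y$, the Schur complement formula and the symmetry of $A$ give
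$$
(A_S^{-1})_{xy}=-\frac{\beta}{p},\qquad p=(V_x+\alpha)(V_y+\alpha')-\beta^2,
$$
where $\alpha,\alpha',\beta$ do not depend on $V_x,V_y$. The coefficients of $p$ are $1$, $\alpha$, $\alpha'$ and $\alpha\alpha'-\beta^2$. Hence $|\beta|^2\le\|p\|^2+\|p\|\le2\|p\|^2$, and (3.1) gives the result. ∎

In this proof, an off-diagonal entry of a symmetric matrix was bounded in terms of principal minors. We need such a bound for matrices of any size, with a loss that is only exponential in the size.

**Lemma 3.3.** *Every complex symmetric $m\times m$ matrix $M$ satisfies*
$$
\det(1+M^*M)\le e^m\sum_{I\subset\{1,\dots,m\}}|\det M_I|^2 .
\tag{3.3}
$$

See Appendix A for the proof.

## 4. Wavefunctions as integration variables

Choose a site $o$, called the root. Put $\Lambda'=\Lambda\setminus\{o\}$ and $G'=A_{\Lambda'}^{-1}$, and let $b\in{\bf C}^{\Lambda'}$ be the indicator of the neighbors of $o$. The *rooted solution* $\psi=\psi^{o,z}$ is defined by
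$$
\psi_o=1,\qquad \psi|_{\Lambda'}=-G'b .
\tag{4.1}
$$
It satisfies $(A\psi)_x=0$ for $x\ne o$, and it does not depend on $V_o$. Lemma 3.2 gives
$$
{\bf E}|\psi_x|\le C .
\tag{4.2}
$$

By Cramer's rule, $\psi_x=p_x/p$ with the multi-affine polynomials $p=\det A_{\Lambda'}$ and $p_x$. If all the $V_u-z$ equal a large number $\lambda$, the leading term of $\psi_x$ is $(-\lambda)^{-d(o,x)}$ times the number of shortest paths from $o$ to $x$. Thus $p_x\neq0$, and almost surely $\psi$ vanishes nowhere.

Let $\Omega$ be the set of nowhere vanishing vectors modulo scalar multiples. We represent its elements by vectors with $\psi_o=1$. It is a group under pointwise multiplication, with the invariant measure
$$
{\rm m}(d\psi)=\prod_{x\ne o}\frac{d^2\psi_x}{|\psi_x|^2}.
$$
For $\psi\in\Omega$ and any site $x$, define
$$
{\cal V}_x(\psi,z)=z-\sum_{y\sim x}\frac{\psi_y}{\psi_x}.
\tag{4.3}
$$
For the rooted solution, ${\cal V}_x=V_x$ whenever $x\ne o$. Let $F(\psi,z)$ be $\det A_{\Lambda'}$ evaluated at the potential ${\cal V}(\psi,z)$. This function is holomorphic on $\Omega$.

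**Lemma 4.1.** *The law of $\psi^{o,z}$ is*
$$
\mu_{o,z}(d\psi)=|F(\psi,z)|^2\prod_{x\ne o}\rho({\cal V}_x)\ {\rm m}(d\psi).
\tag{4.4}
$$

*Proof:* The map $\psi\mapsto({\cal V}_x)_{x\ne o}$ is a bijection from $\{F\ne0\}$ onto the set of potentials on $\Lambda'$ for which (4.1) is defined and vanishes nowhere. That set has full measure. The derivative of the map is $\partial{\cal V}_x/\partial\psi_y=-A_{xy}/\psi_x$. Its real Jacobian is therefore $|F|^2\prod_{x\neq o}|\psi_x|^{-2}$. ∎

For the eigenvectors, define a measure $\mu_{\rm eig}$ of total mass $N$ by
$$
\int f\,d\mu_{\rm eig}={\bf E}\sum_jf(\varphi_j,z_j).
$$
Here and below, $f\ge0$ is invariant under scalar multiplication of its first argument.

**Lemma 4.2.** *Almost surely no eigenvector vanishes at any site. On $\Omega\times{\bf D}$,*
$$
\mu_{\rm eig}(d\psi\,dz)=\left|(\psi^\top\psi)\,F(\psi,z)\right|^2\prod_{x\in\Lambda}\rho({\cal V}_x)\ {\rm m}(d\psi)\,d^2z .
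\tag{4.5}
$$
*Further, for every root $o$,*
$$
{\bf E}\sum_j|P_j(o,o)|^2f(\varphi_j,z_j)\le\|\rho\|_\infty\int_{\bf D}{\bf E}f(\psi^{o,z},z)\,d^2z .
\tag{4.6}
$$

*Proof:* Fix the potential on $\Lambda'$, and consider the rational function
$$
v(z)={\cal V}_o(\psi^{o,z},z)=z+b^\top G'b .
$$
Its derivative is $v'(z)=1+b^\top G'^2b=\psi^\top\psi$, where $\psi=\psi^{o,z}$.

The residue of $G(o,o;z)=\det A_{\Lambda'}/\det A$ at a simple eigenvalue $z_j$ is $-P_j(o,o)$. By (2.2), it follows that $\varphi_j(o)\ne0$ if and only if $\det A_{\Lambda'}\ne0$ at $z_j$. The eigenvalues with $\varphi_j(o)\ne0$ are thus exactly the solutions of $v(z)=V_o$ at which $A_{\Lambda'}$ is invertible. For these, $\varphi_j$ is a multiple of $\psi^{o,z_j}$.

Integrating over $V_o$ with the area formula, and then over the other variables, we obtain
$$
{\bf E}\sum_{j:\,\varphi_j(o)\ne0}f(\varphi_j,z_j)=\int_{\bf D}{\bf E}\left[\rho(v(z))\,|\psi^\top\psi|^2f(\psi,z)\right]d^2z .
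\tag{4.7}
$$

Take for $f$ the indicator that the vector has a zero. The right-hand side vanishes. Since $o$ is arbitrary, the first statement follows, and the restriction in the sum can be dropped. Then (4.7) and (4.4) give (4.5). Finally, $P_j(o,o)=1/(\psi^\top\psi)$ with $\psi=\varphi_j/\varphi_j(o)$, so (4.7) also gives (4.6). ∎

## 5. Site percolation for the wavefunction

The expression (4.3) is singular where $|\psi_y/\psi_x|$ is large. In this section we show that a long path is unlikely to contain many such sites. Throughout, $\psi=\psi^{o,z}$.

Let $\Gamma\subset\Lambda'$ be a connected set of $n$ sites. Let $\hat\Gamma$ consist of the sites of $\Lambda'$ within distance two of $\Gamma$, so that $|\hat\Gamma|\le17n$. We fix the potential outside $\hat\Gamma$, and write $\hat{\bf E}$ and $\hat{\bf P}$ for the conditional expectation and probability. Norms of polynomials now refer to the variables in $\hat\Gamma$. For almost every choice of the fixed values, the polynomials $p_x$ and all the principal minors of $A_{\Lambda'}$ remain nonzero.

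We call edges $\{x_i,y_i\}$, $i=1,\dots,k$, *separated* if any two of them are at distance at least two.

**Lemma 5.1.** *Let $\{x_i,y_i\}$ be separated edges in $\Gamma$. Put $X=\{x_1,\dots,x_k\}$ and $Y=\{y_1,\dots,y_k\}$. Then*
$$
\hat{\bf E}\,|\det G'_{XY}|^{-1}\le C^n .
\tag{5.1}
$$

This is proved in Appendix B from Lemma 3.3. We use it to control the total variation
$$
T_\Gamma=\sum_{\{x,y\}\subset\Gamma,\ x\sim y}\bigl|\log|\psi_x|-\log|\psi_y|\bigr| .
$$

**Proposition 5.2.** *One has ${\bf E}\exp[T_\Gamma/192]\le C^n$.*

*Proof:* For $h:\Gamma\to{\bf Z}$, let $E_h$ be the event that $e^{h_x}\le|\psi_x|<e^{h_x+1}$ for all $x\in\Gamma$. Let $T(h)$ be the sum of $|h_x-h_y|$ over the edges in $\Gamma$. On $E_h$ we have $T_\Gamma\le T(h)+2n$. We bound $\hat{\bf P}(E_h)$ in two ways.

For the first bound, select an edge with the largest $|h_x-h_y|$. Discard the edges within distance one of it, of which there are at most 32, and repeat. This produces separated edges, which we label so that
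$$
\sum_{i=1}^k(h_{y_i}-h_{x_i})\ge T(h)/32 .
\tag{5.2}
$$

Fix the potential outside $Y$, and consider the map $(V_y)_{y\in Y}\mapsto(\psi_x)_{x\in X}$. Since $\partial\psi_x/\partial V_y=-G'_{xy}\psi_y$, its real Jacobian is
$$
|\det G'_{XY}|^2\prod_{y\in Y}|\psi_y|^2 .
$$
The map is injective on the set where this Jacobian is defined and nonzero. Indeed, for two potentials $V,\tilde V$ in that set, the resolvent identity gives
$$
(\tilde\psi-\psi)|_X=-G'_{XY}\,\bigl[(\tilde V-V)\tilde\psi\bigr]\big|_Y ,
$$
and the right-hand side vanishes only if $\tilde V=V$.

The image of $E_h$ lies in the polydisk with radii $e^{h_{x_i}+1}$. Changing variables and using (5.2), we get
$$
\hat{\bf E}\left[|\det G'_{XY}|^2\,{\bf 1}_{E_h}\right]\le\prod_{i=1}^k\pi\|\rho\|_\infty\,e^{2+2h_{x_i}-2h_{y_i}}\le C^ne^{-T(h)/16}.
$$
Hölder's inequality and Lemma 5.1 then yield
$$
\hat{\bf P}(E_h)\le\hat{\bf E}\left[|\det G'_{XY}|^2{\bf 1}_{E_h}\right]^{1/3}\hat{\bf E}\left[|\det G'_{XY}|^{-1}\right]^{2/3}\le C^ne^{-T(h)/48}.
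\tag{5.3}
$$

The second bound controls the overall level of $h$. Fix $x_0\in\Gamma$, and put $h_*=\log(\|p_{x_0}\|/\|p\|)$. Since $\psi_{x_0}=p_{x_0}/p$, Lemma 3.1 shows that both $e^{-h_*}|\psi_{x_0}|$ and its inverse have conditional expectation at most $C^n$. Therefore
$$
\hat{\bf P}(E_h)\le C^ne^{-|h_{x_0}-h_*|}.
\tag{5.4}
$$

Taking the geometric mean of (5.3) and (5.4), we obtain
$$
\hat{\bf E}\,e^{T_\Gamma/192}\le C^n\sum_he^{-T(h)/192}\,e^{-|h_{x_0}-h_*|/2}.
$$
Keep in $T(h)$ only the edges of a spanning tree of $\Gamma$. The sum then factorizes into $n$ uniformly bounded geometric series. Averaging over the fixed variables completes the proof. ∎

We now set up the percolation problem. Choose a compact set $Q\subset U$ with ${\bf P}(V_x\notin Q)\le\varepsilon$, and a number $J>0$. For $(\psi,z)\in\Omega\times{\bf D}$, call a site $x$ *occupied* if
$$
{\cal V}_x(\psi,z)\in Q\qquad\text{and}\qquad\bigl|\log|\psi_y/\psi_x|\bigr|\le J\quad\text{for all }y\sim x .
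\tag{5.5}
$$
A condition of the first kind, which restricts the coupling to a favorable window, is used in the percolation arguments for Landau bands in [23, 24]. The second condition is the one that requires Proposition 5.2.

Let ${\cal O}={\cal O}(\psi,z)$ be the set of occupied sites. An edge is *open* if both its ends are occupied. A self-avoiding path with $n$ edges is *poor* if fewer than $n/20$ of its edges are open.

**Proposition 5.3.** *One can choose $Q$ and $J$, depending only on $\rho$, so that for all $o$, $z$, $x$ and $n\ge25$,*
$$
\mu_{o,z}(\text{some poor path with $n$ edges starts at $x$})\le e^{-n}.
\tag{5.6}
$$

*Proof:* Fix a self-avoiding path with $n$ edges. Remove its sites within distance one of $o$. There are at most five of them, so one of the remaining pieces has $m\ge(n-10)/6\ge n/10$ edges. Let $\Gamma$ consist of this piece and its neighbors. Then $\Gamma\subset\Lambda'$ is connected and $|\Gamma|\le5(m+1)$.

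If the path is poor, fewer than $m/2$ edges of the piece are open. Hence more than $m/4$ of its sites are unoccupied. Either at least $m/8$ of them have $V_u\notin Q$, or at least $m/8$ violate the second condition in (5.5). In the latter case $T_\Gamma\ge Jm/16$.

By independence and Proposition 5.2, the probability that the path is poor is at most
$$
2^{m+1}\varepsilon^{m/8}+C^{5(m+1)}e^{-Jm/3072}.
$$
For small $\varepsilon$ and large $J$, this is at most $e^{-30m}\le e^{-3n}$. There are at most $4^n\le e^{2n}$ paths starting at $x$. ∎

We fix these $Q$ and $J$ for the rest of the paper.

## 6. Complex deformation of the wavefunction

We next show that an occupied region allows the amplitude on one side to be raised relative to the other side, at a controlled cost in probability.

Let $\delta=(\delta_x)_{x\in\Lambda}$ be nonnegative weights, and write $\|\delta\|^2=\sum_x\delta_x^2$. For $\sigma\subset\Lambda$, give the edge $\{x,y\}$ the length $\min\{\delta_x,\delta_y\}$ if $x,y\in\sigma$, and the length zero otherwise. Let $d_\sigma$ be the resulting shortest-path pseudodistance. It increases with $\sigma$ and with $\delta$.

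For disjoint nonempty sets ${\cal A},{\cal B}\subset\Lambda$, define on $\Omega$
$$
Z(\psi)=\frac{\min_{x\in{\cal A}}|\psi_x|}{\left(\sum_{y\in{\cal B}}|\psi_y|^2\right)^{1/2}} .
\tag{6.1}
$$
Let $\mu$ be either $\mu_{\rm eig}$, or $\mu_{o,z}$ with a fixed $z$. Denote its total mass by $|\mu|$.

**Proposition 6.1.** *There are $\delta_*\in(0,1]$ and $K\ge1$, depending only on $\rho$, such that if $\max_x\delta_x\le\delta_*$, then for all $\lambda,t>0$,*
$$
\mu\bigl(Z>\lambda,\ d_{\cal O}({\cal A},{\cal B})\ge t\bigr)\le2e^{K\|\delta\|^2}\,\mu\bigl(Z>\lambda e^{t/2}\bigr)^{1/3}\,|\mu|^{2/3}.
\tag{6.2}
$$

*Proof:* By (4.4) and (4.5), the density of $\mu$ has the form $|\Phi|^2\prod_x\rho_x$, where $\Phi$ is holomorphic in $\psi$. Here $\rho_x=\rho({\cal V}_x)$, except that $\rho_o=1$ in the case of $\mu_{o,z}$. The variable $z$ is never changed in what follows.

*Step 1: Decomposition of the measure.* Choose smooth functions $\chi$ on ${\bf C}$ and $\chi_1$ on ${\bf R}$ with values in $[0,1]$. We require that $\chi=1$ on $Q$ and that $\chi$ have compact support in $U$. We also require that $\chi_1=1$ on $[-J,J]$ and that $\chi_1$ vanish outside $[-J-1,J+1]$. Put
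$$
g_x=\chi({\cal V}_x)\prod_{y\sim x}\chi_1\bigl(\log|\psi_y/\psi_x|\bigr).
$$
Then $g_x=1$ on ${\cal O}$. The density of $\mu$ is the sum over $\sigma\subset\Lambda$ of
$$
f_\sigma=|\Phi|^2\prod_{x\in\sigma}\rho_xg_x^2\ \prod_{x\notin\sigma}\rho_x(1-g_x^2).
\tag{6.3}
$$
In other words, given $(\psi,z)$, we put each site $x$ in $\sigma$ independently with probability $g_x^2$. Wherever $f_\sigma>0$ we have $\sigma\supset{\cal O}$.

*Step 2: The deformation.* For each $\sigma$, define
$$
\tau_x=\min\{d_\sigma(x,{\cal B}),t\},\qquad\psi^\zeta_x=e^{\zeta(\tau_x-\tau_o)}\psi_x\quad(\zeta\in{\bf C}).
\tag{6.4}
$$
For fixed $\sigma$ and $\zeta$, the map $\psi\mapsto\psi^\zeta$ preserves ${\rm m}$.

The factors $\rho_x$ and $g_x$ depend on $\psi$ only through the numbers $w_y=\log(\psi_y/\psi_x)$ with $y\sim x$. These are shifted by $\zeta(\tau_y-\tau_x)$. If $x\notin\sigma$, all the edges at $x$ have length zero, and the factor at $x$ in (6.3) does not change. If $x\in\sigma$, then $|\tau_y-\tau_x|\le\delta_x$.

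Since ${\cal V}_x=z-\sum_ye^{w_y}$, the first and second derivatives of $g_x$ with respect to the $w_y$ are bounded uniformly in $x$ and $z$. In particular, there is $C_1$ such that
$$
|g_x(\psi^\zeta)-g_x(\psi)|\le C_1\delta_x\qquad\text{for }|\zeta|\le1 .
$$
Choose $\delta_*\le\min\{1,1/(4C_1)\}$ so small that, whenever $g_x(\psi)>0$ and $|\zeta|\le1$, the point ${\cal V}_x(\psi^\zeta,z)$ stays in a fixed compact subset of $U$. On that subset, $\log\rho$ has bounded first and second derivatives.

Suppose that $x\in\sigma$, $g_x(\psi)>0$ and $g_x(\psi)\ge2C_1\delta_x$. Then $g_x(\psi^\zeta)\ge g_x(\psi)/2$ on the unit disk. The second derivatives of $\zeta\mapsto\log(\rho_xg_x^2)(\psi^\zeta)$ are thus bounded there by $C\delta_x^2/g_x(\psi)^2$. The linear term of the Taylor expansion averages to zero on the unit circle, so
$$
\int_{-\pi}^{\pi}\log(\rho_xg_x^2)(\psi^{e^{i\theta}})\,\frac{d\theta}{2\pi}\ge\log(\rho_xg_x^2)(\psi)-C_2\frac{\delta_x^2}{g_x(\psi)^2}.
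\tag{6.5}
$$

The nonlocal factor costs nothing. The function $\zeta\mapsto\Phi(\psi^\zeta)$ is entire, and therefore
$$
\int_{-\pi}^{\pi}\log|\Phi(\psi^{e^{i\theta}})|^2\,\frac{d\theta}{2\pi}\ge\log|\Phi(\psi)|^2 .
\tag{6.6}
$$

*Step 3: Admissible sets.* Given $(\psi,z)$, call $\sigma$ *admissible* if
$$
g_x\ge2C_1\delta_x\ \text{ for all }x\in\sigma,\qquad\text{and}\qquad\sum_{x\in\sigma}\delta_x^2/g_x^2\le2\|\delta\|^2 .
$$
The first requirement has conditional probability
$$
\prod_{x:\,g_x<2C_1\delta_x}(1-g_x^2)\ge e^{-8C_1^2\|\delta\|^2}.
$$
Conditioning on it only removes some sites from $\sigma$. The sum in the second requirement then has expectation at most $\|\delta\|^2$. By Markov's inequality, $\sigma$ is admissible with conditional probability at least $\frac12e^{-8C_1^2\|\delta\|^2}$.

Let ${\cal E}$ be the event on the left-hand side of (6.2). Let $\tilde{\cal E}$ be the set of triples $(\psi,z,\sigma)$ such that $(\psi,z)\in{\cal E}$, $f_\sigma>0$ and $\sigma$ is admissible. We have shown that
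$$
\mu({\cal E})\le2e^{8C_1^2\|\delta\|^2}\int_{\tilde{\cal E}}f_\sigma .
\tag{6.7}
$$
The integral includes the sum over $\sigma$ and, in the case of $\mu_{\rm eig}$, the integral over $z$.

*Step 4: Conclusion.* Let $\langle\cdot\rangle_1$ denote the average over $|\theta|\le\pi/3$, and $\langle\cdot\rangle_2$ the average over the remaining two thirds of the circle. On $\tilde{\cal E}$, add (6.6) and the inequalities (6.5), and apply Jensen's inequality on each of the two arcs. This gives
$$
f_\sigma(\psi)\le e^{2C_2\|\delta\|^2}\bigl\langle f_\sigma(\psi^{e^{i\theta}})\bigr\rangle_1^{1/3}\,\bigl\langle f_\sigma(\psi^{e^{i\theta}})\bigr\rangle_2^{2/3}.
\tag{6.8}
$$

On $\tilde{\cal E}$ we also have $d_\sigma({\cal A},{\cal B})\ge t$. Hence $\tau=t$ on ${\cal A}$ and $\tau=0$ on ${\cal B}$, so that
$$
Z(\psi^{e^{i\theta}})=e^{t\cos\theta}Z(\psi).
$$
This exceeds $\lambda e^{t/2}$ on the first arc. By the invariance of ${\rm m}$, the integral over $\tilde{\cal E}$ of the first average in (6.8) is at most $\mu(Z>\lambda e^{t/2})$. That of the second is at most $|\mu|$. Hölder's inequality and (6.7) now give (6.2) with $K=1+8C_1^2+2C_2$. ∎

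It remains to choose the weights. Put
$$
a=\min\{\delta_*,\,(72000K)^{-1}\}.
\tag{6.9}
$$
For a site $x$ and an integer $R$, define
$$
\delta^{x,R}_u=\frac{a}{1+d(x,u)}\,{\bf 1}\{d(x,u)\le R\},\qquad t_R=\frac{a\log R}{120}.
\tag{6.10}
$$

**Lemma 6.2.** *Let $R\ge10^4$ and $\delta=\delta^{x,R}$. Then $K\|\delta\|^2\le t_R/24$. If no poor path with at least $\sqrt R$ edges starts within distance $R$ of $x$, then $d_{\cal O}(x,y)\ge t_R$ whenever $d(x,y)\ge R$.*

*Proof:* There are at most $16\cdot4^j$ sites $u$ with $2^j\le d(x,u)<2^{j+1}$. Hence
$$
\|\delta\|^2\le a^2(17+16\log_2R)\le25a^2\log R=3000\,a\,t_R ,
$$
and the first claim follows from (6.9).

Consider a self-avoiding path from $x$ to $y$. For each $j$ with $\sqrt R\le2^j\le R/2$, take the $2^j$ edges which follow its first arrival at distance $2^j$ from $x$. These segments have no edge in common, and the $j$-th one stays within distance $2^{j+1}$ of $x$. It is not poor, so it contains at least $2^j/20$ open edges, each of length at least $a/(3\cdot2^j)$.

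Each segment thus contributes at least $a/60$. The number of segments is at least $\frac12\log_2R-2\ge\frac12\log R$. ∎

## 7. Decay estimates for the resolvent

In this section we prove Theorems 2.2 and 2.3. Take $y$ as the root $o$, and put $\psi=\psi^{o,z}$ and $R=d(x,o)$. For $R<10^4$, the bounds (2.5) and (2.6) follow from Lemma 3.2 and from (7.3) below. We therefore assume $R\ge10^4$.

We apply Proposition 6.1 to $\mu_{o,z}$ with ${\cal A}=\{x\}$ and ${\cal B}=\{o\}$, so that $Z=|\psi_x|$.

For a general sample, take $\delta=\delta^{x,R}$ and $t=t_R$. By Proposition 5.3 and Lemma 6.2,
$$
{\bf P}\bigl(d_{\cal O}(x,o)<t\bigr)\le2(2R+1)^2e^{-\sqrt R}\le Ce^{-t}.
$$

For a sample of width at most $W$, take instead
$$
\delta_u=\frac aW\,{\bf 1}\{d(x,u)\le R\},\qquad t=\frac{aR}{20W}.
$$
Then $\|\delta\|^2\le3a^2R/W=60at$. If $d_{\cal O}(x,o)<t$, the first $R$ edges of a minimizing self-avoiding path from $x$ form a poor path. This has probability at most $e^{-R}\le e^{-t}$.

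In both cases $K\|\delta\|^2\le t/24$. Moreover, (4.2) gives ${\bf P}(|\psi_x|>e^{t/4})\le Ce^{-t/4}$. Choosing $\lambda=e^{-t/4}$ in (6.2), we obtain
$$
{\bf P}\bigl(|\psi_x|>e^{-t/4}\bigr)\le Ce^{-t}+Ce^{t/24}e^{-t/12}\le Ce^{-t/24}.
\tag{7.1}
$$

Consider first the Green function. We have $G(x,o;z)=G(o,o;z)\psi_x$. By (7.1) and Lemma 3.2, the event $|G(x,o;z)|>e^{-t/8}$ has probability at most $Ce^{-t/24}$. On this event we use Hölder's inequality and Lemma 3.2 once more. The result is
$$
{\bf E}|G(x,o;z)|\le e^{-t/8}+Ce^{-t/72}.
\tag{7.2}
$$

Consider next the spectral projections. By (2.2),
$$
|P_j(x,o)|^2=|P_j(o,o)|^2\left|\frac{\varphi_j(x)}{\varphi_j(o)}\right|^2=|P_j(x,x)|^2\left|\frac{\varphi_j(o)}{\varphi_j(x)}\right|^2 .
$$
For each $j$, use the expression in which the ratio is at most one. Applying (4.6) with the roots $o$ and $x$, we get, for any two sites,
$$
{\bf E}\sum_j|P_j(x,o)|^2\le\|\rho\|_\infty\int_{\bf D}{\bf E}\left[\min\{1,|\psi^{o,z}_x|^2\}+\min\{1,|\psi^{x,z}_o|^2\}\right]d^2z .
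\tag{7.3}
$$
By (7.1), the right-hand side is at most $Ce^{-t/24}$. Inserting the two values of $t$ proves (2.5) and (2.6).

Finally, $|\varphi_j^\top\varphi_j|\le1$ implies $|\varphi_j(x)\varphi_j(y)|\le|P_j(x,y)|$. Apply Markov's inequality to (2.6), and sum over the $N^2$ pairs of sites. With probability at least $1-C/N$,
$$
|\varphi_j(x)\varphi_j(y)|^2\le N^3e^{-c\,d(x,y)/W}\qquad\text{for all }j,x,y .
$$
Choose $y=x_j$ with $|\varphi_j(x_j)|^2\ge1/N$. This gives (2.7). ∎

## 8. Concentration of the eigenvectors

We now prove Theorem 2.1. The normalization of the eigenvector replaces the a priori bound (4.2). To cover all the eigenvectors at once, we deform around several sites simultaneously.

Let $N$ be large, and put $R=\lfloor N^{1/4}\rfloor$ and $t=t_R$. Then
$$
\frac{a\log N}{500}\le t\le\frac{\log N}{480}.
\tag{8.1}
$$

Let ${\cal G}$ be the set of $(\psi,z)$ for which there is no poor path with at least $\sqrt R$ edges. Since ${\rm Tr}\,P_j=1$, we have $\sum_o|P_j(o,o)|^2\ge1/N$. Summing (4.6) over the roots and using Proposition 5.3, we obtain
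$$
\mu_{\rm eig}({\cal G}^c)\le CN^3e^{-\sqrt R}.
\tag{8.2}
$$

We want to bound the fraction of sites with large amplitude,
$$
\nu(\psi)=\frac1N\,\#\left\{x:\ |\psi_x|>e^{-t/4}N^{-1/2}\|\psi\|_2\right\}.
$$
Fix a positive integer $k$. For ${\bf x}=(x_1,\dots,x_k)\in\Lambda^k$, set
$$
{\cal A}=\{x_1,\dots,x_k\},\qquad{\cal B}=\{u:\ d(u,{\cal A})\ge R\},\qquad\delta_u=\max_i\delta_u^{x_i,R}.
$$
The complement of ${\cal B}$ has at most $\ell=k(2R+1)^2\le9k\sqrt N$ sites. In particular, ${\cal B}$ is nonempty for large $N$. Lemma 6.2 gives $K\|\delta\|^2\le kt/24$, and $d_{\cal O}({\cal A},{\cal B})\ge t$ on ${\cal G}$.

Write $Z_{\bf x}$ for the corresponding function (6.1), and ${\rm Av}$ for the average over ${\bf x}\in\Lambda^k$. If all the $x_i$ are among the sites counted in $\nu(\psi)$, then $Z_{\bf x}(\psi)>e^{-t/4}N^{-1/2}$. Proposition 6.1 and the concavity of the cube root therefore yield
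$$
\int_{\cal G}\nu^k\,d\mu_{\rm eig}\le2e^{kt/24}N^{2/3}\left[{\rm Av}\ \mu_{\rm eig}\bigl(Z_{\bf x}>e^{t/4}N^{-1/2}\bigr)\right]^{1/3}.
\tag{8.3}
$$

The last average can be estimated for each $\psi$ separately. Let $S$ be a set of $\ell$ sites carrying the largest values of $|\psi_u|$, and put $s=\sum_{u\notin S}|\psi_u|^2>0$. For every ${\bf x}$ we have $\sum_{u\in{\cal B}}|\psi_u|^2\ge s$. Hence $Z_{\bf x}>e^{t/4}N^{-1/2}$ forces
$$
|\psi_{x_i}|^2>e^{t/2}s/N\qquad\text{for all }i .
$$
At most $\ell+Ne^{-t/2}$ sites satisfy this inequality. By (8.1), that number is at most $2Ne^{-t/2}$ for large $N$. Since $\mu_{\rm eig}$ has mass $N$, the average in (8.3) is at most $N(2e^{-t/2})^k$. Consequently
$$
\int_{\cal G}\nu^k\,d\mu_{\rm eig}\le2^{k+1}Ne^{-kt/8}.
$$

Combining Markov's inequality with (8.2), we arrive at
$$
{\bf P}\left(\nu(\varphi_j)>e^{-t/16}\text{ for some }j\right)\le\mu_{\rm eig}\bigl(\nu>e^{-t/16}\bigr)\le2^{k+1}Ne^{-kt/16}+CN^3e^{-\sqrt R}.
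\tag{8.4}
$$

Put $c=a/8000$. By (8.1), both $e^{-t/16}$ and $e^{-t/4}$ are at most $N^{-c}$. Given $D$, choose $k\ge(D+2)/c$. The right-hand side of (8.4) is then at most $N^{-D}$ for large $N$, which proves (2.3).

The sites not counted in (2.3) carry mass at most $N^{-2c}$. The Schwarz inequality on the remaining sites gives
$$
\sum_x|\varphi_j(x)|^4\ge(1-N^{-2c})^2N^{-1+c},
$$
and (2.4) follows. ∎

## Appendix A. Proof of Lemma 3.3

We use the following theorem of Gurvits [21]. Let $B_1,\dots,B_m$ be positive semidefinite Hermitian $m\times m$ matrices with $\sum_iB_i=1$ and ${\rm Tr}\,B_i=1$ for every $i$. Then
$$
\frac{\partial^m}{\partial t_1\cdots\partial t_m}\det\Bigl(\sum_it_iB_i\Bigr)\ge\frac{m!}{m^m}.
\tag{A.1}
$$
A related application of inequalities of this type to subdeterminants appears in [25].

Put $L=(1+M^*M)^{-1/2}$. Let $\alpha_i$ and $\beta_i$ be the $i$-th rows of $L$ and $ML$, respectively, and define
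$$
B_i=\alpha_i^*\alpha_i+\beta_i^*\beta_i .
$$
Then $\sum_iB_i=L(1+M^*M)L=1$. Since $ML^2M^*=1-(1+MM^*)^{-1}$, we have
$$
{\rm Tr}\,B_i=[(1+M^*M)^{-1}]_{ii}+1-[(1+MM^*)^{-1}]_{ii}.
$$
The symmetry of $M$ gives $MM^*=(M^*M)^\top$. The two diagonal entries therefore cancel, and ${\rm Tr}\,B_i=1$.

Expand $\det(\sum_it_iB_i)$ by the Cauchy–Binet formula. A term proportional to $t_1\cdots t_m$ selects the row $\beta_i$ for $i$ in some set $I$, and the row $\alpha_i$ for $i\notin I$. Its coefficient is $|\det M_I|^2(\det L)^2$. Thus (A.1) reads
$$
\frac{\sum_I|\det M_I|^2}{\det(1+M^*M)}\ge\frac{m!}{m^m}\ge e^{-m}.\qquad∎
$$

## Appendix B. Proof of Lemma 5.1

Let $S$ consist of $X\cup Y$ and its neighbors in $\Lambda'$. Put $O=\Lambda'\setminus S$, and let $B$ be the set of sites of $O$ adjacent to $S$. Both $S$ and $B$ lie in $\hat\Gamma$. Consider the multi-affine polynomials
$$
p=\det A_{\Lambda'},\qquad q=\det A_{\Lambda'\setminus Y,\ \Lambda'\setminus X},\qquad r=\det A_O .
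$$
Jacobi's identity for complementary minors gives $\det G'_{XY}=\pm q/p$. We show that
$$
\|q\|\ge\|r\|>0,\qquad\text{and}\qquad|p(V)|\le C^n\|r\|\quad\text{almost surely}.
\tag{B.1}
$$
Lemma 3.1 then gives $\hat{\bf E}|p/q|\le C^n\|r\|/\|q\|\le C^n$, which is (5.1).

For the first inequality, differentiate $q$ with respect to all the $V_u$ with $u\in S\setminus(X\cup Y)$. This deletes the corresponding rows and columns, and leaves $\pm\det A_{X\cup O,\,Y\cup O}$. We have $A_{XO}=0$, and $A_{XY}$ is the identity matrix because the edges are separated. The derivative is therefore $\pm r$, so $\|q\|\ge\|r\|$.

For the second inequality, let $M=(A_O^{-1})_{BB}$, which is almost surely defined and is symmetric. The Schur complement formula gives
$$
p=r\,\det\bigl(A_S-A_{SB}MA_{BS}\bigr).
$$
Here the operator norms satisfy $\|A_S\|\le2\kappa+9$ and $\|A_{SB}\|\le4$. Let $s_j(M)$ be the singular values of $M$ in decreasing order, continued by zeros. The $j$-th singular value of the matrix in parentheses is at most $2\kappa+9+16s_j(M)$. Multiplying these bounds and applying Lemma 3.3, we obtain
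$$
|p|^2\le C^n|r|^2\det(1+M^*M)\le C^n\sum_{I\subset B}|r\det M_I|^2 .
\tag{B.2}
$$

By Jacobi's identity, $r\det M_I=\det A_{O\setminus I}$. This is the derivative of $r$ with respect to the variables $V_u$, $u\in I$, so its norm is at most $\|r\|$. By Lemma 3.1, its value has modulus at most $C^n\|r\|$. The sum in (B.2) has at most $2^{17n}$ terms, and (B.1) follows. ∎
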